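\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Path}{\mathrm{Path}}
\DeclareMathOperator*{\colim}{colim}
\title{Rigid characteristic classes of foliations and their values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent {\bf Abstract.}
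We show that rigid secondary classes of smooth foliations, although constant in
smooth families, can take every real value on rational cycles. More generally, for
$m<n$ and $0<d\le 4n-3m$, every real Gelfand--Fuks homology class of degree $d$ and
codimension $n$ that comes from codimension $m$ is realized, up to an integer factor,
by a smooth Haefliger structure on the $d$-sphere. Consequently, for $n\ge 15$ the
torus $T^{2n+3}$ carries a continuum of codimension $n$ foliations with homotopic
plane fields, no two of which can be smoothly deformed into each other. Moreover, a
rigid class can change under arbitrarily $C^\infty$-small perturbations.

\section{Introduction}

The Connes--Moscovici algebra $\Hc_{FM}$ of an $n$-manifold is the universal source
of characteristic classes in transverse geometry. Khalkhali and Rangipour \cite{kr}
showed that its cyclic cohomology is determined by its structure of para-Hopf
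algebroid. Connes and Moscovici \cite{cm} identified the periodic theory with the
Gelfand--Fuks cohomology $H^*(\fa_n)$ of formal vector fields on $\R^n$. These
results describe the classes, but not the numbers that they produce on actual
foliations. Let $F\Gamma_n$ be the classifying space of framed $C^\infty$ Haefliger
structures of codimension $n$, and let $H_d(\fa_n)$ be the dual of $H^d(\fa_n)$. On
spheres, these numbers are recorded by the Bott--Haefliger map \cite{bh}
$$\chi:\pi_d(F\Gamma_n)\otimes\Q\longrightarrow H_d(\fa_n).$$
In this paper we prove that, for $m<n$ and $0<d\le 4n-3m$, the image of $\chi$
contains the whole {\it real} vector space
$\mathrm{im}\,(H_d(\fa_m)\to H_d(\fa_n))$ (Theorem \ref{main}).

The classical way to obtain all real values is to deform a foliation, as Thurston
\cite{th1} and Heitsch \cite{he2} did. This cannot work for the {\it rigid} classes,
those that extend to codimension $n+1$, since they are constant in smooth families
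\cite{he1}. For flat bundles, rigidity forces the set of values to be countable
\cite{cs}. For foliations, the closest earlier work is that of Hurder
\cite{hu1,hu2}. He obtained non-zero rigid classes of framed foliations from normal
Pontrjagin classes, and used them to distinguish countable families of foliations up
to deformation. Our theorem shows that the analogy with flat bundles fails. For each
$n\ge15$ there are rigid classes, defined without a framing, that take all real
values on rational cycles (Corollary \ref{values}). Hence the space of foliations of
a closed manifold can have a continuum of smooth path components, and rigid classes
need not be locally constant on it (Corollary \ref{components}).

The main difficulty is to integrate a Lie algebra cycle to a finite cycle of a
discrete pseudogroup. We first integrate it approximately. We obtain chains $z_k$ of
diffeomorphisms of $\R^m$ such that $\partial z_k=0$ and $z_k\sim c\,z_{k+1}$ for a
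fixed integer $c$, both up to errors smaller than every exponential in $k$. We then
use $n-m$ new coordinates to interpolate between almost equal diffeomorphisms. What
remains of the errors lies in very thin slabs, where there is room to add up
infinitely many cycles, and a geometric series removes it. Each new coordinate deals
with four homological degrees, and this accounts for the range in the theorem.

Several ideas are borrowed. Infinite repetition of small supports goes back to Mather
\cite{ma} and Tsuboi \cite{ts}, and fibrewise joins to Schwarz \cite{sc}. The
combination of nilpotent approximation with infinite sums is modelled on the work of
Corti\~nas and Thom on operator ideals \cite{ct}. The presentation of the real
numbers in Lemma \ref{tensor} is in the spirit of Clausen and Scholze \cite{cls}. We
do not settle whether $H^*(\fa_n)\to H^*(F\Gamma_n;\R)$ is injective in all degrees,
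and we do not claim that our bounds on the codimension are sharp.

\section{Asymptotic homology}

In this section we define a homology theory for sequences of chains of subexponential
length. We then compute it for diffeomorphisms that are known only up to a very small
error. Throughout the paper the integer $k$ tends to infinity, and sequences that
agree for large $k$ are identified.

Let $\Sc$ be the category of sequences $T=(T_k)$ of finite sets with
$|T_k|\le2^{o(k)}$. Its morphisms are sequences of maps, and $*$ denotes its final
object. A {\it family} over $T$ is a collection $x_{k,t}$ with $t\in T_k$. For a
Fr\'echet space $F$, let $F_a(T)$ consist of the families of {\it order} $\ge a$,
that is, those with
$$\max_t\|x_{k,t}\|\le 2^{-ak+o(k)}$$
for every continuous seminorm. Families in $F_\infty=\bigcap_aF_a$ are called
{\it rapid}, and we put $\bar F=F_0/F_\infty$. These are presheaves on $\Sc$. Let
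$R(T)\subset\R_0(T)$ be the group of integer families. Summation over fibres makes
$R$ a covariant functor.

\begin{definition}
For a bounded below complex $C$ of presheaves of abelian groups on $\Sc$, put
$$\Theta_VC=C\otimes^{L}_{\Sc}R(-\times V)\qquad(V\in\Sc).$$
The {\rm asymptotic homology} $H^\flat_i(C)$ is the homology of this complex for
$V=*$. A map is an {\rm equivalence} if every $\Theta_V$ turns it into a
quasi-isomorphism.
\end{definition}

The functors $\Theta_V$ preserve cones and filtered colimits. We use three further
facts.
\begin{itemize}
\item[AH1)] Let $\Z[T]$ be the free presheaf on $T$. Then
$\Theta_V(C\otimes\Z[T])\simeq\Theta_{T\times V}C$, as one checks on free presheaves.
Taking resolutions, we see that tensoring with a presheaf of $\Q$-vector spaces
preserves equivalences.
\item[AH2)] Let $X$ be the presheaf of sets $F_a/F_b$, where $a<b\le\infty$. Its
category of elements is filtered: disjoint unions exist, and so do coequalizers,
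because a sum of $2^{o(k)}$ terms of order $\ge b$ has order $\ge b$. Thus $X$ is a
filtered colimit of representable presheaves, and $\Theta_V\Z[X]$ lies in degree
zero. For $V=*$ it consists of integer combinations, of length $2^{o(k)}$, of
elements of order $\ge a$, modulo such combinations of differences $[x]-[x']$ with
$x-x'$ of order $\ge b$. The same argument applies to the presheaf of sets
$Z_T:V\mapsto R(V\times T)$.
\item[AH3)] The substitution $k\mapsto k+1$ acts on $\Sc$ and on $R$. When it acts
compatibly on $C$, it induces a {\it shift} operator $s$ on $H^\flat_*(C)$.
\end{itemize}

\begin{definition}
A presheaf $M$ of $\Q$-vector spaces is {\rm summable} if it is extended to an
additive functor on integer matrices, each element of $R(V\times T)$ giving a map
$M(T)\to M(V)$. We write $M[T]=M(-\times T)$.
\end{definition}

\begin{example}{\rm
The presheaves $F_a/F_b$ are summable. The presheaves $L_T=Z_T\otimes\Q$ are the free
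summable presheaves.}
\end{example}

\begin{lem}\label{sum}
Let $M$ be summable. Then the natural map $\Theta_VM\to M(V)$ is a quasi-isomorphism,
and $M\otimes L_T\to M[T]$ is an equivalence.
\end{lem}
\begin{proof}
By AH2, $\Theta_V\Z[BZ_T]$ consists of the families over $V$ of bar chains of
$\Z^{T_k}$ whose coefficients and entries have $\ell^1$-norm at most $2^{o(k)}$. The
bar resolution and the cubical resolution of $\Z^{T_k}$ have contracting homotopies,
given by coning and by combing along the coordinate axes. In each degree these
increase the number of cells, and their distance from the origin, at most
polynomially and uniformly in the rank. The same is then true of the usual comparison
maps and homotopies between the two resolutions. So the $i$-th homology consists of
the families in $\Lambda^i\Z^{T_k}$ of norm at most $2^{o(k)}$, and multiplication by
$2$ on $Z_T$ acts on it by $2^i$.

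On the other hand, the wedge product gives a quasi-isomorphism
$\Q[BZ_T]\to\bigoplus_i\Lambda^iL_T[i]$. Taking the eigenspace with eigenvalue $2$,
we find $\Theta_VL_T\simeq L_T(V)$. The first assertion follows by resolving $M$ by
sums of the $L_T$. In particular $\Q[T]\to L_T$ is an equivalence. By AH1,
$\Theta_V(M\otimes L_T)\simeq M(T\times V)$, which is the second assertion.
\end{proof}

\begin{lem}\label{tensor}
Let $F$ be a Fr\'echet space, and let $E$ be isomorphic to the space of rapidly
decreasing sequences. Then
$\bar F\otimes_\Q\bar E\to\overline{F\widehat\otimes E}$ is an equivalence.
\end{lem}
\begin{proof}
We first prove the analogous statement with $\R$ in place of $E$. For $M$ summable
put
$$\mathcal K(M)=\colim_H\big(M[z]/z^H\xrightarrow{\ 1-2z\ }M[z]/z^H\big).$$
Here $H$ runs through the subexponential integer sequences with $H_k/k\to\infty$, and
the transition maps are truncations. We claim that evaluation at $z=1/2$ gives
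quasi-isomorphisms $\mathcal K(L_*)\to\bar\R$ and $\mathcal K(\bar F)\to\bar F$.
Evaluation is onto, in the first case by binary expansion. The equation $x=(1-2z)y$
has the solution
$$y_j=\sum_{i\le j}2^{j-i}x_i=2^jx(1/2)-\sum_{i>j}2^{j-i}x_i .$$
Truncate at a sufficiently slowly growing $H$. The first formula then shows that $y$
is rapid if $x$ is. The second shows that $y$ has order $\ge0$ if $x(1/2)$ is rapid.
This proves the claim. By Lemma \ref{sum},
$\bar F\otimes\mathcal K(L_*)\to\mathcal K(\bar F)$ is an equivalence. Hence so are
$\bar F\otimes\bar\R\to\bar F$ and, after tensoring with $L_T$, the map
$\bar F\otimes\bar\R[T]\to\bar F[T]$.

It remains to show that $\overline{F\widehat\otimes E}$ is the filtered union of the
$\bar F[T]$ with $T_k=\{1,\dots,N_k\}$, for every $F$ including $F=\R$. The seminorms
of $F\widehat\otimes E$ are $\sup_jj^r\|x_j\|_r$. On families supported in $T$ the
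factor $j^r$ does not affect the order, so $\bar F[T]$ embeds. If $x$ has order
$\ge0$, choose $r_k\to\infty$ with $\sup_jj^{r_k}\|x_j\|_{r_k}\le2^k$, and put
$N_k=\lceil2^{k/\sqrt{r_k}}\rceil$. The part of $x$ with $j>N_k$ is then rapid.
\end{proof}

Let $K\subset\R^m$ be a closed cube, and let $\fg=\fg_K$ be the Lie algebra of vector
fields supported in $K$. The tangent function identifies $\fg$ with a Schwartz space,
so Lemma \ref{tensor} applies to $E=\fg$. For $1\le b\le\infty$, the families
$\Gc_b=\id+\fg_b$ form presheaves of groups of diffeomorphisms. Two elements of
$\Gc_1$ are congruent modulo $\Gc_b$ exactly when their difference lies in $\fg_b$.
Taylor's formula gives $[\Gc_1,\Gc_b]\subset\Gc_{b+1}$ and
$\Gc_b/\Gc_{b+1}\cong\fg_b/\fg_{b+1}$.

Let $\Lambda^i=\widehat\Lambda^i\fg$ be the completed Chevalley--Eilenberg complex.
Define a complex of presheaves by
$$\Lambda(b)_i=(\Lambda^i)_i/(\Lambda^i)_{i-1+b},\qquad i\ge1.$$
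We write group simplices homogeneously, as $(g_0,\dots,g_i)$ modulo right
multiplication. For $\lambda\in\Delta^i$ put
\begin{equation}\label{int}
g_\lambda=\sum_a\lambda_ag_a,\qquad
\theta=d_\lambda g_\lambda\circ g_\lambda^{-1},\qquad
I(g_0,\dots,g_i)=\frac1{i!}\int_{\Delta^i}\theta^{\wedge i}.
\end{equation}
The form $\theta$ is flat and is invariant under right multiplication. By Stokes'
theorem, with the usual signs, $I$ is a chain map from the reduced integral chains
$\widetilde C(\Gc_1/\Gc_b)$ to $\Lambda(b)$.

\begin{prop}\label{vanest}
The map $I$ induces an isomorphism
$$H^\flat_*\big(\widetilde C(\Gc_1/\Gc_\infty)\big)\cong
H_*\big(\Lambda(\infty)(*)\big).$$
\end{prop}
\begin{proof}
First let $b$ be an integer, and let $\fn_b=\fg_1/\fg_b$, regarded as a nilpotent Lie
algebra over $\Q$. By Taylor's formula, $\theta$ modulo $\fg_b$ is a polynomial form
with coefficients in $\fn_b$. So $I$ factors as
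$$\widetilde C(\Gc_1/\Gc_b)\longrightarrow\Lambda^{>0}_\Q\fn_b
\longrightarrow\Lambda(b).$$
For a nilpotent rational Lie algebra $\fn$, the simplicial set of flat polynomial
forms is a $K(\exp\fn,1)$, and integration identifies its reduced integral homology
with $H_{>0}(\fn)$. This is Sullivan's theorem \cite{su} when $\fn$ has finite
dimension, and the general case follows by filtered unions. Our simplicial map induces
a homomorphism $\Gc_1/\Gc_b\to\exp\fn_b$, which is bijective on each quotient
$\fg_j/\fg_{j+1}$. Hence the first arrow is a quasi-isomorphism.

To study the second arrow, put $\varepsilon=2^{-k}$ and $F=\fg^{\widehat\otimes i}$.
Then $\fn_b$ is the cokernel of the injection
$\varepsilon^{b-1}:\bar\fg\to\bar\fg$. By Lemma \ref{tensor}, $\fn_b^{\otimes i}$ is
equivalent to the Koszul complex on $\bar F$ with differential
$\varepsilon^{b-1}\partial_0$, where $\partial_0$ is the acyclic Koszul differential
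of $(1,\dots,1)$. Its homology in degree zero is $F_i/F_{i-1+b}$. In degree $j>0$,
passing from $2b$ to $b$ multiplies by $\varepsilon^{jb}$, and so kills the homology.
Now take alternating parts and apply Lemma \ref{sum}. The maps
$\Lambda^i_\Q\fn_b\to\Lambda(b)_i$ induce isomorphisms of pro-groups, indexed by $b$,
in asymptotic homology. Therefore the asymptotic homology of the cone $D(b)$ of $I$ is
pro-zero in each degree.

Finally consider an asymptotic cycle of $D(\infty)$, described as in AH2. For every
finite $b$ its image in $D(b)$ is a boundary. So it is the sum of a boundary, of
$2^{o(k)}$ differences of simplices congruent modulo $\Gc_b$, and of a Lie algebra
chain of order $\ge b$. Choose an increasing sequence $k_b$ such that, for $k\ge k_b$,
this identity holds and all the estimates on its terms hold for the first $b$
seminorms, with $k/b$ in place of $o(k)$. Use the $b$-th identity for
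$k_b\le k<k_{b+1}$. This exhibits the cycle as a boundary in $D(\infty)$.
\end{proof}

\section{Loop groups and infinite sums}

In this section we introduce groups of diffeomorphisms supported in very thin slabs,
and show that geometric series can be summed in their homology.

A {\it gauge} is a sequence $w_k\ge k$. A family is {\it $w$-rapid} if, for every
$C$, it is eventually bounded by $2^{-Cw_k}$. Replacing $o(k)$ by $o(w_k)$ in the
definitions of $\Sc$ and $R$ gives a category $\Sc^w$ and a notion of $w$-summable
presheaf. A gauge is {\it regular} if
$$w_k=kc_k,\qquad 1\le c_k\to\infty,\qquad 0\le c_{k+1}-c_k\le1/k.$$
In that case $1\le w_{k+1}-w_k=O(\log k)$. By a diagonal argument, countably many
$w$-rapid sequences are $v$-rapid for some gauge $v$ with $w=o(v)$. If $w_k=k$, we can
take $v$ regular.

Let $U=(-1,1)^m$, and use coordinates $(x,y_1,\dots,y_j)$ on $U\times\R^j$. A
diffeomorphism $\id+u$ is {\it cylindrical in $y_i$ off $Z$} if both
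$\partial u/\partial y_i$ and the $y_i$-component of $u$ vanish wherever
$y_i\notin Z$. A {\it contraction} of $U$ is a homothety with ratio in $(0,1)$ and
centre in $U$.

\begin{definition}
Declare each of $y_1,\dots,y_{j-1}$ to be {\rm free} or {\rm pinned}. For each pinned
$y_i$ fix a compact set $I_i\subset[-3,3]$, possibly empty, and a sequence $d_i$ such
that $-\log_2d_i$ is a regular gauge. For $T\in\Sc^w$, the {\rm loop group}
$\Lc^w(T)$ consists of the families $h$ of diffeomorphisms of $U\times\R^j$ such that,
for some compact $K\subset U$ and some $w$-rapid $\rho>0$:
\begin{itemize}
\item[L1)] $h-\id$ is $w$-rapid in every $C^r$-norm;
\item[L2)] $h$ is supported in $\{x\in K,\ |y_j|\le\rho\}$;
\item[L3)] for $i<j$, $h$ is cylindrical in $y_i$ off $[-\rho,\rho]$ if $y_i$ is
free, and off $d_iI_i$ if $y_i$ is pinned.
\end{itemize}
We denote by $P^w_*(T)$ the primitive part of $H_*(\Lc^w(T);\Q)$.
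\end{definition}

For regular $w$, a {\it shift} on $\Lc^w$ is given by
$(sh)_k=D_kh_{k+1}D_k^{-1}$. Here $D_k$ multiplies each pinned $y_i$ by
$d_{i,k}/d_{i,k+1}$. It multiplies the free coordinates and $y_j$ by any chosen
positive factors whose logarithms are $O(\log k)$.

\begin{prop}\label{loop}
{\rm(a)} The presheaf $P^w$ is $w$-summable, compatibly with the maps $P^v\to P^w$
for $w\le v$.

{\rm(b)} Conjugation by a contraction of $U$ acts trivially on $P^w$. So does
conjugation by a dilation of $y_j$, or of a free coordinate, whose ratio has logarithm
$O(\log k)$.

{\rm(c)} If $w$ is regular and $c$ is a positive integer, then $1-cs$ is bijective on
$P^w(*)$.
\end{prop}
\begin{proof}
Write $\Lc_\rho$ for the subgroup with given $K$ and $\rho$. Any finite collection of
classes and of relations between them lives in some $\Lc_\rho$. If two homomorphisms
have commuting images, then their product induces the sum of the induced maps on
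primitives.

Write $h^\nu$ for the translate of $h$ by $\nu$ in the direction $y_j$. If the family
$\nu$ is $w$-rapid, then on $\Lc_\rho$ this translation is conjugation by
$$y_j\longmapsto y_j+\nu\,\kappa(x)\,\kappa'(y_j/\rho').$$
Here $\kappa$ and $\kappa'$ are cut-off functions, and $\rho'$ is $w$-rapid but decays
so slowly that all $\rho/\rho'^r$ and $\nu/\rho'^r$ are $w$-rapid. This conjugator
lies in $\Lc^w$, so such translations act trivially on homology.

(a) We first prove an induction principle. Let $a\in P^w(T\times\{0,\dots,N\})$, and
suppose that the families $(a_i)$ and $(a_{i+1})$ agree over
$T\times\{0,\dots,N-1\}$. Then $a_0=a_N$. Indeed, let $S[p,q]$ be the homomorphism
$h\mapsto\prod_{i=p}^qh_i^{3i\rho}$. We have
$$S[0,N-1]_*a+a_N=S[0,N]_*a=a_0+S[1,N]_*a,$$
and $S[1,N]_*a$ is a translate of $S[0,N-1]_*a$.

Given $p:T'\to T$, choose $w$-rapid positions $\nu(t')$ that are $3\rho$-separated
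within each fibre. We call the homomorphism
$h\mapsto\prod_{p(t')=t}h_{t'}^{\nu(t')}$ a {\it stacking}. Its effect $p_!$ on
primitives does not depend on the positions. To see this, number $T'_k$ from $1$ to
$N_k$, and stack only the first $i$ members of a class. Let $a_i$ be the difference of
the results for two choices of positions. Then $a_0=0$, and the family $a_{i+1}-a_i$
is the difference of two translates of one class. Hence $a_N=0$.

Composites and base changes of stackings are stackings, and
$P^w(T\sqcup T')=P^w(T)\oplus P^w(T')$. So spans $V\leftarrow T'\to T$ act additively
and functorially on $P^w$. Up to isomorphism, spans are matrices with non-negative
integer entries. Taking differences proves (a).

(b) Write the map in question as the time-one map of an affine flow $\phi^\tau$. A
given class $a$ comes from $P^v$ for some $v$ with $w=o(v)$. Put
$N=2^{\lceil\sqrt{vw}\rceil}$ and $\phi=\phi^{1/N}$. By (a) we can form
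$b=\sum_{0\le i<N}\phi^i_*a$ in $P^v$. Since $\phi$ carries stackings to stackings,
$$\phi_*b-b=\phi^N_*a-a.$$
Now cut off $\phi-\id$ in $x$. Cut it off also in $y_j$ and in the dilated coordinate,
at the scale $\rho'=2^{-v^{1/4}w^{3/4}}$. The sequence $\rho'$ and all the sequences
$1/(N\rho'^r)$ are $w$-rapid, so the result lies in $\Lc^w$. By L2 and L3 it induces
the same conjugation as $\phi$ on a subgroup carrying $b$. Thus $\phi_*b=b$ in $P^w$.

(c) By (b) we may assume that $D_k$ moves only the pinned coordinates. For $k\le l$,
let $E_{kl}$ be conjugation by $D_k\cdots D_{l-1}$. On $l$-th members of families we
have
$$\|E_{kl}h-\id\|_r\le C\|h-\id\|_{r+1},$$
uniformly in $k$ and $l$. Indeed, the only derivatives that grow are those of a pinned
component $u^{y_i}$ that involve no $\partial/\partial y_i$. They are multiplied by
$d_{i,k}/d_{i,l}$, and by L3 they are bounded by $6d_{i,l}$ times their
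$y_i$-derivative.

We may take $\rho_k=2^{-e_kw_k}$, with $e_k$ increasing to infinity as slowly as we
please. Put
$$\gamma_k=2^{-w_k\sqrt{e_{k-1}}},\qquad \nu_k=\sum_{l\ge k}\gamma_l.$$
Then $\nu_k$ and all $\rho_k/\gamma_{k+1}^r$ are $w$-rapid. Let $T_l=\{0,\dots,l\}$.
For $h\in\Lc_\rho(T)$ define
$$\Sigma^+(h)_k=\prod_{l\ge k}(E_{kl}h_{l,k})^{\nu_l},\qquad
\Sigma^-(h)_k=\prod_{l\ge k}(E_{kl}h_{l,k})^{\nu_{l+1}}.$$
The factors have disjoint supports and tend to the identity $w$-rapidly in every
$C^r$-norm. So the products are smooth, and $\Sigma^\pm$ are homomorphisms to
$\Lc^w(*)$.

We claim that $\Sigma^+_*=\Sigma^-_*$ on primitives. Both maps are products of an even
and an odd part, so we may restrict $l$ to one parity. Choose integers $N_l$ with
$\delta_l=\gamma_l/N_l\in[3\rho_l,6\rho_l]$. Let $S$ be the homomorphism that places a
copy of the $l$-th factor at each point $\nu_{l+1}+i\delta_l$ with $0\le i<N_l$. Let
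$S'$ do the same for $0<i\le N_l$. There is an element of $\Lc^w(*)$ that translates
the $l$-th row of copies by $\delta_l$, for all $l\ge k$ of our parity at once. To
construct it, cut off the $l$-th translation within distance $\gamma_{l+1}/3$ of
$[\nu_{l+1},\nu_l]$, and cut it off in $x$. These regions are disjoint, and the
$C^r$-norm on the $l$-th one is $O(\rho_l/\gamma_{l+1}^r)$. Thus $S$ and $S'$ are
conjugate. Subtracting their common factor, given by $0<i<N_l$, proves the claim.

For $\epsilon=0,1$ put $(s_\epsilon h)_{l,k}=E_{l,l+1}h_{l+1,k+\epsilon}$. Directly
from the definitions,
$$\Sigma^+(h)_k=h_{k,k}^{\nu_k}\cdot\Sigma^-(s_0h)_k,\qquad
s\Sigma^+(h)=\Sigma^-(s_1h).$$
Given $a\in P^w(*)$, use (a) to form $\hat a\in P^w(T)$ with
$\hat a_{l,k}=c^{l-k}a_l$. This is allowed because $l=o(w_l)$. We have
$s_1\hat a=\widehat{sa}$ and $s_0\hat a=c\,\widehat{sa}$, and
$$\Sigma^+_*\hat a=a+\Sigma^-_*s_0\hat a .$$
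If $a=csa$, then $s_0\hat a=\hat a$, and the claim gives $a=0$. For arbitrary $a$, the
same identity says that $(1-cs)\Sigma^+_*\hat a=a$.
\end{proof}

\section{The values of rigid classes}

In this section we prove the main theorem and apply it to foliations. We first recall
what we need about Gelfand--Fuks cohomology.

The space $H^*(\fa_n)$ is finite dimensional, vanishes in degrees $1,\dots,2n$, and is
represented by cocycles invariant under homotheties \cite{go}. A cocycle $\alpha$ of
degree $q+m$ on $\fa_m$ defines a cocycle on compactly supported vector fields by
$$\widetilde\alpha(\xi_1,\dots,\xi_q)=\pm\int
\alpha(j^\infty_x\xi_1,\dots,j^\infty_x\xi_q,\partial_1,\dots,\partial_m)\,dx,$$
with the sign dictated by integration along the fibre. We use the following classical
result (\cite{ha}; see also \cite{bs,sh}).

\medskip\noindent
{\it The continuous cohomology of the compactly supported vector fields on an open
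$m$-cube is finite dimensional in each degree. For $q>0$, the map
$\alpha\mapsto\widetilde\alpha$ is injective on $H^{q+m}(\fa_m)$.}
\medskip

\noindent Indeed, by Haefliger's theorem this cohomology is that of $\Omega^mY_m$,
where $Y_m$ is the Gelfand--Fuks space, and $\widetilde\alpha$ is the iterated
cohomology suspension of $\alpha$. By Vey's theorem \cite{go}, $Y_m$ is rationally a
wedge of spheres.

\begin{lem}\label{cycles}
For $q>0$, every linear functional on $H^{q+m}(\fa_m)$ has the form
$\alpha\mapsto\widetilde\alpha(\xi)$, where $\xi\in\widehat\Lambda^q\fg_K$ is a cycle
and $K\subset U$ is a closed cube.
\end{lem}
\begin{proof}
Suppose that $\widetilde\alpha$ vanishes on all cycles of $\fg_K$. We must show that
the class of $\alpha$ is zero. Let $K'$ be a closed cube in the interior of $K$. The
restriction map from $q$-cocycles of $\fg_K$ to $H^q(\fg_{K'})$ has finite rank, since
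it factors through the cohomology for the interior of $K$. Its kernel is a continuous
image of the (DFS)-space of pairs $(z,b)$ with $z|_{K'}=\delta b$. By the open mapping
theorem this kernel is closed. By the Hahn--Banach theorem and reflexivity,
$\widetilde\alpha$ is a limit of coboundaries, so it lies in the kernel. Now apply
injectivity on the interior of $K'$.
\end{proof}

We next construct the groups in which the approximate cycles will be corrected. Let
$G$ be the identity component of the group of compactly supported diffeomorphisms of
$U$. Let $\Gc$ be the union of the groups $\Gc_1$ over all closed cubes in $U$, and put
$\Hc=\Gc\rtimes G$. Its elements are families $h$ that converge to an element $\lim h$
of $G$. Fix a regular gauge $w^0_k=kc_k$. Let $\Nc\subset\Gc$ be the subgroup of
families with $h-\id$ $w^0$-rapid, and put $\bar\Hc=\Hc/\Nc$. For $1\le j\le\ell$ put
$$w^j_k=kc_k^{1/(j+1)},\qquad d_j=2^{-w^{j-1}}.$$
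These gauges are regular. The sequence $d_j$ is $w^j$-rapid, and it is much larger than
every $w^{j-1}$-rapid sequence.

A face of $\Pi_j=(\Delta^2)^j$ is a sequence $F=(F_1,\dots,F_j)$ of non-empty subsets
of $\{0,1,2\}$. A family has {\it $w$-type $F$} if it is cylindrical in each $y_i$,
$i\le j$, off the set given by the following table, for some $w$-rapid $\rho$:
$$\begin{array}{c|c|c|c|c|c}
F_i&\text{vertex}&01&12&012&02\\ \hline
\text{set}&\emptyset&d_i[-3,-1]&d_i[1,3]&d_i[-3,-1]\cup d_i[1,3]&[-\rho,\rho]
\end{array}$$
By induction on $j$ we define groups $\Gamma_F$ of families of diffeomorphisms of
$U\times\R^j$, together with surjections $\Gamma_F\to\bar\Hc$. Each element will have
$w^j$-type $F$. It will differ by a $w^j$-rapid family from any lift to $\Hc$ of its
image in $\bar\Hc$. Diffeomorphisms in fewer variables are always extended by the
identity.

For $j=0$ the group is $\Hc$. Let $F$ be a face of $\Pi_{j-1}$, let $w$ be $w^{j-1}$
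or $w^j$, and let $e$ be a real sequence. Define $\Path(F,w,e)$ to be the group of
families $h$ on $U\times\R^j$, of $w$-type $F$ and supported over a compact subset of
$U$, such that for some $w$-rapid $\rho$:
\begin{itemize}
\item[P1)] $h=h^-\in\Hc$ for $y_j\le e-\rho$, and $h=h^+\in\Gamma_F$ for
$y_j\ge e+\rho$;
\item[P2)] $h^-$ and $h^+$ have the same image in $\bar\Hc$, and $h-h^-$ is
$w$-rapid.
\end{itemize}
Taking the two ends gives an exact sequence
\begin{equation}\label{ext}
1\longrightarrow\Lc^w\longrightarrow\Path(F,w,e)\longrightarrow
\Hc\times_{\bar\Hc}\Gamma_F\longrightarrow1 .
\end{equation}
The kernel is a loop group translated by $e$, in which $y_i$ is free exactly when
$F_i=02$. For surjectivity use $h^-+\kappa((y_j-e)/\rho)(h^+-h^-)$, with a smooth step
function $\kappa$ and a slowly decaying $w$-rapid $\rho$. Let $o$ be a vertex of
$\Pi_{j-1}$, so that $\Gamma_o=\Hc$. We put
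\begin{gather*}
\Gamma_{F,0}=\Gamma_{F,1}=\Hc,\qquad \Gamma_{F,2}=\Gamma_F,\\
\Gamma_{F,01}=\Path(o,w^{j-1},-2d_j),\qquad \Gamma_{F,12}=\Path(F,w^{j-1},2d_j),\\
\Gamma_{F,012}=\Gamma_{F,01}\times_\Hc\Gamma_{F,12},\qquad
\Gamma_{F,02}=\Path(F,w^j,0).
\end{gather*}
In $\Gamma_{F,012}$ the two paths are glued along $y_j=0$. This makes it a subgroup of
$\Gamma_{F,02}$.

The groups $\Gamma_F$ form a diagram over the faces of $\Pi_\ell$. To describe the
maps, place the vertices $0,1,2$ at $y_i=-\infty,0,+\infty$. To pass from $F_i$ to a
face $F_i'$, keep $h$ over the convex hull of $F_i'$ and extend it cylindrically.

We compare this diagram with one that records only the ends. Let $\check\Gamma=\Hc$
for $j=0$. Let $\check\Gamma_{F,F_j}$ be the fibre product over $\bar\Hc$ of one copy
of $\Hc$ for each element of $F_j\cap\{0,1\}$, together with $\check\Gamma_F$ if
$2\in F_j$. Taking ends gives a map of diagrams $\Gamma_F\to\check\Gamma_F$. By
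(\ref{ext}), each of its components is a finite composite of surjections whose kernels
are loop groups.

All these groups carry two commuting operators, compatible with all the maps. The first
is the shift $(sh)_k=D_kh_{k+1}D_k^{-1}$, where $D_k$ multiplies every $y_i$ by
$d_{i,k}/d_{i,k+1}$. For the second, fix contractions $A_1,A_2$ of $U$ with disjoint
images, and put
$$\psi(h)=A_1hA_1^{-1}\cdot A_2hA_2^{-1}.$$

For a group $\Gamma$ with a homomorphism $\lim:\Gamma\to G$, let
$X\Gamma=(E\Gamma\times SG)/\Gamma$. Here $SG$ is the smooth singular complex of $G$,
and $\Gamma$ acts on the right. Denote rational chains by $C$, and form the total
complexes
$$\mathcal E=\bigoplus_{F\subset\Pi_\ell}C(X\Gamma_F)[\dim F],\qquad
\check{\mathcal E}=\bigoplus_{F\subset\Pi_\ell}C(X\check\Gamma_F)[\dim F].$$
They compute the homology of the two homotopy colimits. There are natural maps
$\mathcal E\to\check{\mathcal E}\to C(X\bar\Hc)$.

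\begin{lem}\label{lift}
Let $q\le4\ell$, and let $\zeta\in H^\flat_q(C(X\bar\Hc))$ satisfy $\zeta=cs\zeta$ for
a positive integer $c$. Then there are a rational polynomial $f$ with $f(2)=1$, and a
class $Z\in H^\flat_q(\mathcal E)$ with $Z=csZ$, such that $Z$ maps to $f(\psi)\zeta$.
\end{lem}
\begin{proof}
Each $X\check\Gamma_F\to X\bar\Hc$ is a fibration whose fibre is a power of $B\Nc$. By
induction on $\ell$, the homotopy colimit of these fibres is the join of $2\ell+1$
copies of $B\Nc$. This join is $4\ell$-connected. So the cone of
$\check{\mathcal E}\to C(X\bar\Hc)$ has no homology in degrees $\le4\ell+1$, and the
map is an isomorphism on $H^\flat_q$. We may therefore regard $\zeta$ as a class of
$\check{\mathcal E}$.

Consider one of the surjections $\Gamma\to\Gamma''$ above, with kernel a loop group
$\Lc$. By Proposition \ref{loop}(b), $\psi$ acts by $2$ on the primitives of $\Lc$. It
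also acts by $2$ on the primitives of $X\Gamma''$. Indeed, on a finite subcomplex,
$A_i$ acts as conjugation by some $g\in G$. This is induced by left multiplication by
$g$ on $E\Gamma''\times SG$, which is equivariantly homotopic to the identity because
$G$ is connected. The iterated coproducts embed the graded pieces of the coradical
filtration of homology in tensor powers of the primitives. Hence, in each positive
degree, the homology of $\Lc$ and that of $X\Gamma''$ are killed by products of factors
$\psi-2^i$ with $i\ge1$.

The group $\Gamma$ acts trivially on $H_*(\Lc;\Q)$. Indeed, a contraction moves $\Lc$
off the support of any given element, and it induces a surjection on homology. To see
the latter, note that a finitely generated subgroup of $\Lc$ is supported over a compact
subset of $U$. Placing two classes side by side in $y_j$, far apart, defines a product
on $H_*(\Lc;\Q)$ for sufficiently large separation. It is independent of that
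separation, since one factor can be translated alone by an element of $\Lc$ along a row
of copies, as in Proposition \ref{loop}. We shall not need this product, however. It is
enough to know that the action is trivial on the primitives, which follows from
Proposition \ref{loop}(b). It is then trivial on every graded piece of the coradical
filtration, and this weaker statement is all that is used below.

The Serre spectral sequence
$$E^2_{ab}=H_a\big(X\Gamma'';\widetilde H_b(\Lc;\Q)\big)\Longrightarrow
H_{a+b+1}(X\Gamma'',X\Gamma;\Q)$$
now has $E^2$ built from the groups $H_a(X\Gamma'')\otimes\mathrm{gr}_i\widetilde
H_b(\Lc)$, where $\psi$ acts on the second factor by $2^i$. Localize $\Q[\psi]$ at the
ideal $(\psi-2)$. Only the terms with $a=0$ and $i=1$ survive. So the localized
relative homology presheaves are the $P^w_{*-1}$. By Lemma \ref{sum} and Proposition
\ref{loop}(a), the localized relative asymptotic homology is $P^w_{*-1}(*)$. By
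Proposition \ref{loop}(c), $1-cs$ is bijective on it.

By the five lemma, $1-cs$ is bijective on the localized asymptotic homology of the cone
$D$ of $\mathcal E\to\check{\mathcal E}$. Consider the localized exact sequence
$$H^\flat_{q+1}(D)\to H^\flat_q(\mathcal E)\to H^\flat_q(\check{\mathcal E})\to
H^\flat_q(D).$$
Injectivity of $1-cs$ on the last term shows that $\zeta$ lifts. Surjectivity on the
first term lets us correct the lift so that $1-cs$ kills it. Clearing denominators gives
$f$ and $Z$.
\end{proof}

\begin{theorem}\label{main}
Let $1\le m<n$ and $0<d\le4n-3m$. Then the image of
$$\chi:\pi_d(F\Gamma_n)\otimes\Q\longrightarrow H_d(\fa_n)$$
contains the image of $H_d(\fa_m)\to H_d(\fa_n)$.
\end{theorem}
\begin{proof}
We may assume $d>2n$. Put $\ell=n-m$, $q=d-m$ and $c=2^q$, so that $q\le4\ell$. By
Lemma \ref{cycles}, it suffices to realize the functional
$\alpha\mapsto\widetilde\alpha(\xi)$ for a cycle $\xi\in\widehat\Lambda^q\fg_K$. Here
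$\alpha$ is a homothety invariant $d$-cocycle on $\fa_n$, and $\widetilde\alpha$ is
formed from its restriction to $\fa_m$.

By Proposition \ref{vanest}, there is a unique asymptotic class $\zeta$ of
$\Gc_1/\Gc_\infty$ with $I(\zeta)=[c^{-k}\xi]$. By uniqueness, $\zeta=cs\zeta$. The
group $\Gc_\infty$ is the filtered union of its subgroups of $w^0$-rapid families, over
the regular gauges $w^0$. So $\zeta$ and this relation lift to the quotient by one of
these subgroups. Use that gauge to define $\bar\Hc$, and map $\zeta$ to $X\bar\Hc$ by
means of the constant simplices at $1\in G$. Let $f$ and $Z$ be given by Lemma
\ref{lift}.

We now turn $Z$ into Haefliger structures. Pass from the derived tensor product to the
ordinary one. Then $Z$ is represented by a finite sum of families of simplices, with
coefficients of size at most $2^{o(k)}$. For a simplex $(h_0,\dots,h_r;g_\lambda)$ of
$X\Gamma_F$ put
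$$h_\lambda=\sum_a\lambda_a\,g_\lambda(\lim h_a)^{-1}h_a,\qquad
\theta=d_\lambda h_\lambda\circ h_\lambda^{-1}.$$
For large $k$, $h_\lambda$ is $C^1$-close to $g_\lambda$, and so is a diffeomorphism
of $\R^n$. The right action of $h\in\Gamma_F$ replaces $h_\lambda$ by $h_\lambda h$, so
$\theta$ is well defined. The graphs $\lambda\mapsto h_\lambda(z)$ foliate
$\Delta^r\times\R^n$ with codimension $n$, and the directions of $\R^n$ frame the normal
bundle. Up to the sign convention, the associated flat $\fa_n$-valued form is
$$\omega=j_z^\infty\theta-\sum_adz_a\,\partial_a.$$

Choose a rapid $\rho$ so large that all the sets in the table above that occur in our
finitely many families lie in $(-\rho,\rho)$. Let $Y:\Pi_\ell\to\R^\ell$ be the product
of the affine maps sending $0,1,2$ to $-\rho,0,\rho$. Pull back the foliation along
$$F\times\Delta^r\times\bar U\longrightarrow\Delta^r\times\R^n,\qquad
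(p,\lambda,x)\longmapsto(\lambda,x,Y(p)).$$
For $F'\subset F$, an element of $\Gamma_F$ agrees with its image in $\Gamma_{F'}$ on
an invariant neighbourhood of $\bar U\times Y(F')$. Hence these framed Haefliger
structures agree along all faces.

For each large $k$ we thus obtain a finite complex $B_k$ with cells $F\times\Delta^r$,
a rational $q$-cycle $Z_k$ on it, and a framed Haefliger structure on
$B_k\times\bar U$. Near $B_k\times\partial U$ the structure is pulled back from the
point foliation of the contractible space $\R^n$. So it defines a map
$(B_k)_+\wedge S^m\to F\Gamma_n$. The rational homology of a suspension is spherical.
Therefore the image of $Z_k\times[\bar U,\partial U]$ comes from an element
$z_k\in\pi_d(F\Gamma_n)\otimes\Q$.

The number $\alpha(z_k)$ is the sum of the integrals of $\alpha(\omega)$ over the
cells, since this form vanishes near $\partial U$. For large $k$ it depends only on the
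class $Z$, and not on its representative or on $\rho$. Conjugation by $D_k$ merely
rescales $Y$ and the framing by positive constants. So the relation $Z=csZ$ gives
\begin{equation}\label{exact}
\alpha(z_k)=c\,\alpha(z_{k+1})\quad\text{for all large }k.
\end{equation}

The coefficients of $\alpha(\omega)$ are bounded independently of $k$, and $dY$ is
rapid. Hence the cells with $\dim F>0$ contribute a rapid sequence. If $F$ is a vertex,
then $\Gamma_F=\Hc$, and a cell contributes
$$\beta=\widetilde\alpha\Big(\frac1{q!}\int_{\Delta^q}\theta^{\wedge q}\Big).$$
Modulo rapid sequences, the cocycle $\beta$ is defined on $X\bar\Hc$. The cocycle
$\widetilde\alpha$ is local and homothety invariant, so $\beta\circ\psi=2\beta$.
Comparing with (\ref{int}), we find, modulo rapid sequences,
$$\alpha(z_k)\equiv\beta(f(\psi)\zeta)\equiv f(2)\,\beta(\zeta)\equiv
c^{-k}\,\widetilde\alpha(\xi).$$
Thus $c^k\alpha(z_k)$ tends to $\widetilde\alpha(\xi)$, and by (\ref{exact}) it is
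eventually constant. Apply this to a finite basis of $H^d(\fa_n)$. For large $k$, the
element $c^kz_k$ realizes the given functional exactly.
\end{proof}

Recall that the secondary classes of unframed foliations of codimension $n$ come from
$$WO_n=\Lambda(h_1,h_3,\dots)\otimes\R[c_1,\dots,c_n]/(\deg>2n),\qquad dh_i=c_i,$$
where the odd indices are at most $n$. The algebra $W_n$, in which all of
$h_1,\dots,h_n$ occur, computes $H^*(\fa_n)$. If $i$ is odd and $i+j\ge n+2$, then
$h_ic_j$ is a cocycle in $WO_{n+1}$. So its class in $H^*(WO_n)$ is rigid \cite{he1}.

\begin{corollary}\label{values}
Let $p\ge n+2$. Consider the rigid classes $h_ic_j\in H^{2p-1}(WO_n)$ with
$$i\ \text{odd},\qquad i+j=p,\qquad 3\max(i,j)\le4n+1-2p,$$
taking one class for each unordered pair $\{i,j\}$. Any assignment of real numbers to
these classes is realized by an element of $\pi_{2p-1}(F\Gamma_n)\otimes\Q$. For
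$n=12$ and for every $n\ge15$, there is such a class in degree $2n+3$.
\end{corollary}
\begin{proof}
Put $m=\lfloor(4n+1-2p)/3\rfloor$. In $W_m$ the cocycles $h_ic_j$ and $h_jc_i$ are
cohomologous. Hence our classes restrict to distinct elements of the Vey basis of
$H^*(\fa_m)$ \cite{go}, and Theorem \ref{main} applies with $d=2p-1$.

For $p=n+2$ the condition reads $3\max(i,j)\le2n-3$. We can always choose $i$ odd with
$\max(i,j)\le n/2+2$, which suffices for $n\ge18$. For $n=12,15,16,17$ take $h_7c_7$,
$h_9c_8$, $h_9c_9$ and $h_9c_{10}$, respectively.
\end{proof}

\begin{corollary}\label{components}
Let $n=12$ or $n\ge15$. Let $M$ be a closed connected oriented manifold of dimension
$2n+3$, and let $\tau$ be a plane field of codimension $n$ on $M$ with trivial normal
bundle. Then $M$ carries a continuum of $C^\infty$ foliations with tangent fields
homotopic to $\tau$, no two of which are joined by a smooth family of foliations. One of
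them is the $C^\infty$-limit of a sequence of others on which a rigid class takes
pairwise distinct values.
\end{corollary}
\begin{proof}
By Corollary \ref{values}, some rigid class takes a continuum of values on framed
Haefliger structures on $S^{2n+3}$. Pull these structures back along a map
$M\to S^{2n+3}$ of degree one. Thurston's theorem \cite{th2} states that, in
codimension at least two, a Haefliger structure whose normal bundle is isomorphic to
that of $\tau$ is concordant to a foliation with tangent field homotopic to $\tau$.
Choose one such foliation for each value. By rigidity, no two of them lie in a smooth
family. Finally, the space of plane fields is separable and metrizable in the
$C^\infty$ topology. So our uncountable set contains a point that is not isolated in
it.
\end{proof}

\medskip\noindent{\bf Note on the proof of Lemma \ref{lift}.}
The assertions in its third paragraph about all of $H_*(\Lc;\Q)$, and about a product
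on it, are only sketched and form no part of the proof. The argument that is used is
the following. Given $\gamma\in\Gamma$, choose a contraction $A$ of $U$ whose image
misses the projection to $U$ of the support of $\gamma$. Then $\gamma$ commutes with
$A\Lc A^{-1}$. Since $A$ acts trivially on primitives by Proposition \ref{loop}(b), so
does $\gamma$. Hence $\gamma$ acts trivially on each graded piece of the coradical
filtration, because these pieces embed in tensor powers of the primitives.

\end{document}
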